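\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Convergence to self-similarity in Smoluchowski's coagulation equation for the planar shear kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the scaling hypothesis for Smoluchowski's coagulation equation with the kernel
\[
K(x,y)=\big(x^{1/2}+y^{1/2}\big)^2,
\]
which models discs in a planar shear flow. Up to dilation there is exactly one self-similar solution with unit mass and finite second moment, and every solution in this class approaches it exponentially fast. The typical size grows like $e^{bt}$, where $b\in(3.15,3.32)$ is a nonlinear eigenvalue that does not depend on the data. The kernel has homogeneity one and is not solvable, and the proof uses no small parameter. It rests on a weighted $L^2$ estimate for the linearized equation, in which the weight is the infinitesimal dilation of the solution itself.
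\end{abstract}

\section{Introduction}

Smoluchowski's equation describes a dilute population of particles that grow by merging in pairs. The number density $f(x,t)$ of particles of size $x>0$ solves
\begin{equation}\label{smolu}
\partial_t f(x,t)=\frac12\int_0^x K(x-y,y)f(x-y,t)f(y,t)\,dy-f(x,t)\int_0^\infty K(x,y)f(y,t)\,dy .
\end{equation}
Smoluchowski \cite{Smo} computed the rate $K$ for two mechanisms, Brownian motion and laminar shear. In a linear shear flow in dimension $d$, two balls with radii $r$ and $s$ meet at a rate proportional to $(r+s)^d$, which gives $K(x,y)=(x^{1/d}+y^{1/d})^d$. For $d=1$ this formula reduces to the additive kernel $x+y$. This article is about the planar case
\begin{equation}\label{kernel}
K(x,y)=\big(x^{1/2}+y^{1/2}\big)^2 .
\end{equation}
The same expression is the geometric cross-section of two aggregates of fractal dimension two in space. It belongs to the family $(x^{1/D}+y^{1/D})^d$, whose scaling exponents are studied in \cite{CS}.

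According to the scaling hypothesis, solutions of \eqref{smolu} with a homogeneous kernel forget their data and become self-similar for large times. For the constant and the additive kernel this can be read off from the Laplace transform, and the domains of attraction are known \cite{Ber,MP}. For other kernels of homogeneity less than one, uniqueness of the profile has been proved near the constant kernel \cite{NV,NTV} and for $K=2(xy)^{-\alpha}$ \cite{Lau}. Stability has been proved near the constant kernel \cite{CT,Thr}.

The shear kernels have homogeneity one, and this creates a further difficulty. Self-similar solutions now have the form $f(x,t)=e^{-2bt}f_*(xe^{-bt})$, and the rate $b$ cannot be found by dimensional analysis \cite{vDE}. For the additive kernel and unit mass, the closed equation for the second moment gives $b=2$ for the rapidly decaying profile. For general kernels of homogeneity one with $K(0,1)>0$, Herrmann, Niethammer and Vel\'azquez \cite{HNV} conjecture that there is a rapidly decaying profile for a critical value of $b$, which solves an eigenvalue problem. The closest rigorous result is due to Bonacini, Niethammer and Vel\'azquez \cite{BNV}. They construct profiles with fat tails for large $b$ and, for a class of kernels that includes \eqref{kernel}, exclude profiles with $b$ close to one. We know of no published proof of uniqueness of the rapidly decaying profile, or of convergence to it, for a non-solvable kernel of this type. We prove both for \eqref{kernel}.

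We normalize the mass by $\int xf\,dx=1$, which amounts to choosing the unit of time, and we work with the radius $r=\sqrt x$. Let $\mu_t$ be the image of $xf(x,t)\,dx$ under $x\mapsto r$. By a \emph{solution} we mean a weakly continuous family $(\mu_t)_{t\ge0}$ of probability measures on $(0,\infty)$ such that
\begin{equation}\label{weak}
\frac{d}{dt}\int g\,d\mu_t=\iint\Big(1+\frac rs\Big)^2\Big(g\big(\sqrt{r^2+s^2}\big)-g(r)\Big)\mu_t(dr)\mu_t(ds)
\end{equation}
for all $g\in C^1(0,\infty)$ for which $g$ and $rg'$ are bounded. For such $g$ the integrand is bounded and continuous. We write $m_p(\mu)=\int r^p\,d\mu$, so that $m_2$ is the second moment of $f$.

Let $D_\lambda\mu$ be the image of $\mu$ under $r\mapsto\lambda r$. These dilations map solutions to solutions. We call $\mu$ a \emph{self-similar profile with rate $b$} if $D_{e^{bt/2}}\mu$ is a solution. Distances are measured by
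\begin{equation}\label{norm}
\|\mu-\nu\|=\int_0^\infty|U_\mu(z)-U_\nu(z)|\,dz,\qquad U_\mu(z)=\int\Big(1-\frac zr\Big)_+^2\mu(dr).
\end{equation}
Thus $U_\mu(z)$ is the area that remains when a layer of width $z$ is removed from every disc. It determines $\mu$, because $U_\mu''(z)=2\int_{r>z}r^{-2}\,d\mu$.

\begin{theorem}\label{T.main}
For the kernel \eqref{kernel} there exist $b\in(3.15,3.32)$ and a self-similar profile $\mu_*$ with rate $b$ such that the following holds.
\begin{itemize}
\item[(i)] For every solution with $m_2(\mu_0)<\infty$ there are $\lambda,C>0$ such that $D_{\lambda e^{-bt/2}}\mu_t\to\mu_*$ weakly as $t\to\infty$, and
\[
\big\|D_{\lambda e^{-bt/2}}\mu_t-\mu_*\big\|\le Ce^{-t/250}.
\]
\item[(ii)] Every self-similar profile with $m_2<\infty$ has rate $b$ and is a dilation of $\mu_*$.
\item[(iii)] There are $a,c>0$ such that $\int e^{ar^2}d\mu_*<\infty$ and $\mu_*(\{r^2\le x\})\sim c\,x^{1/b}$ as $x\to0$.
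\end{itemize}
\end{theorem}

The last statement is the integrated form of $f_*(x)\sim c'x^{-\tau}$. The polydispersity exponent $\tau=2-1/b$ lies between $1.68$ and $1.70$, while the additive kernel has $\tau=3/2$. We have not optimized the rate in (i). The theorem does not cover the shear kernel in dimension three, where the constants in our estimates are worse and we have not been able to close the argument.

The proof is organized as follows. In Section \ref{S.apriori} we show that every solution eventually satisfies $m_2\le\frac74m_1^2$, and that $m_1$ then grows at a rate larger than $1.578$ (Lemma \ref{L.Y}). In Section \ref{S.convergence} we join two solutions by a curve of solutions and consider the derivative $h$ of $U_\mu$ along this curve. It solves a linear equation with an explicit kernel (Lemma \ref{L.rep}). This kernel changes sign, so the maximum principle does not apply. However, by dilation invariance $n=-3zU_\mu'$ is a positive solution of the same equation. The main estimate, Proposition \ref{P.main}, says that the distance in $L^2(dz/n)$ from $h$ to the multiples of $n$ has a square that grows at a rate of at most $1.57$. This is slower than the growth of $m_1$, and so the evolution contracts modulo dilations.

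Several of the tools are known. The comparison of suitably rescaled solutions in a weak norm is used in \cite{NV,NTV,CLT}, with norms built from the Laplace transform. The identity for $h^2/n$ is that of the general relative entropy method \cite{MMP}, although here the dissipation has no obvious sign. Proving contraction by differentiating along a curve of solutions follows \cite{OW}.

\section{A priori estimates}\label{S.apriori}

\subsection{Approximation by atomic data}

We use the uniqueness theorem of Fournier and Lauren\c{c}ot \cite{FL}. If $K$ is symmetric and locally Lipschitz on $(0,\infty)^2$, with $0\le K\le C(x+y)$ and $\min(x,y)|\partial_xK|\le Cy$, then a weak measure solution of \eqref{smolu} with locally bounded mass is determined by its initial value. The kernel \eqref{kernel} satisfies these conditions, so solutions of \eqref{weak} are unique.

Consider data $\mu_0=\sum_{i=1}^Np_i\delta_{r_i}$ with $p_i>0$. We label clusters by multi-indices $k\in\N_0^N\setminus\{0\}$ and put $|k|=\sum_ik_i$, $r_k^2=\sum_ik_ir_i^2$ and $K_{kl}=(r_k+r_l)^2$. Then $\mu_t=\sum_kc_k(t)r_k^2\delta_{r_k}$, where
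\begin{equation}\label{discrete}
\frac{d}{dt}c_k=\frac12\sum_{l+l'=k}K_{ll'}c_lc_{l'}-\lambda_kc_k,\qquad\lambda_k=\sum_lK_{kl}c_l .
\end{equation}
Initially $c_k=p_i/r_i^2$ if $k$ is the $i$-th unit vector, and $c_k=0$ if $|k|\ge2$. Since $K_{kl}\le C(|k|+|l|)$, the usual truncation argument (see \cite{BC}) gives a global mass-conserving solution of \eqref{discrete} whose moments are all locally bounded in time. All $c_k$ are positive for $t>0$. We call these solutions \emph{atomic}. They satisfy
\begin{equation}\label{moments}
m_1'=\beta(\mu_t)\,m_1,\qquad m_2'=2m_2+2m_1^2,
\end{equation}
where
\[
\beta(\mu)=\frac1{2m_1}\iint Q\,d\mu\,d\mu,\qquad Q(r,s)=\frac{(r+s)^2}{r^2s^2}\Big((r^2+s^2)^{3/2}-r^3-s^3\Big).
\]
If $r^2+s^2=1$ and $p=r+s\in(1,\sqrt2]$, then $2rs=p^2-1$ and $2(1-r^3-s^3)=(p-1)^2(p+2)$. Hence $Q/(r+s)=2-2(p+1)^{-2}$, and by homogeneity
\begin{equation}\label{betabounds}
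\frac32\le\frac{Q(r,s)}{r+s}\le4(\sqrt2-1),\qquad\frac32\le\beta\le4(\sqrt2-1)<1.66 .
\end{equation}

\begin{lemma}\label{L.cont}
For every $\mu_0$ with $m_2(\mu_0)<\infty$ there is a unique solution, and it satisfies $m_1'=\beta(\mu_t)m_1$. If $\mu_0^j\to\mu_0$ weakly and $m_2(\mu_0^j)$ is bounded, then for every $t$ we have $\mu_t^j\to\mu_t$ weakly, $m_1(\mu^j_t)\to m_1(\mu_t)$ and $\|\mu_t^j-\mu_t\|\to0$.
\end{lemma}

\begin{proof}
Suppose first that the solutions $\mu^j$ are atomic. By \eqref{moments} we have $m_2(\mu_t^j)\le e^{4t}m_2(\mu^j_0)$. Moreover $\int g\,d\mu_t^j$ is nonincreasing in $t$ if $g$ is nonincreasing. So the measures are tight in $(0,\infty)$ on bounded time intervals, and by \eqref{weak} they are equicontinuous in time. Every limit point is a solution, and by uniqueness the whole sequence converges.

The bound on $m_2$, together with \eqref{betabounds} and $U_\mu(z)\le\min(1,m_2z^{-2})$, allows us to pass to the limit in $m_1$, in $\beta$ and in the norm. If we choose the approximation such that $m_2(\mu_0^j)\to m_2(\mu_0)$, we also find $m_2(\mu_t)\le e^{4t}m_2(\mu_0)$. With this bound the same argument applies to arbitrary sequences.
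\end{proof}

\subsection{Two auxiliary functions}

With $\br r=\sqrt{1+r^2}$ we define
\begin{equation}\label{FV}
F(r)=\frac{d^3}{dr^3}\Big[(1+r)^2\big(\br r-r\big)\Big],\qquad
V(r)=\frac16\frac{d^3}{dr^3}\Big[(1+r)^2\big(\br r^3-r^3\big)\Big].
\end{equation}
The following elementary facts are proved in the Appendix.

\begin{lemma}\label{L.FV}
The functions $F$ and $V$ are bounded on $[0,\infty)$ and satisfy:
\begin{itemize}
\item[(a)] $F(r)\le9r$ for $r\le\frac12$, $\;F(r)\le\frac65$ for $r\ge\frac12$, and $F(r)<0$ for $r\ge\frac{12}5$;
\item[(b)] $rF(r)\le1$ and $r^4F(r)\le\frac12$ for all $r$;
\item[(c)] $V$ is decreasing on $[0,1]$;
\item[(d)] $V(r)\le2-\frac r2$ for $r\le\frac34$, $\;V(r)\le1.538$ for $r\ge\frac34$, and $V(r)\le1.507$ for $r\ge1$.
\end{itemize}
\end{lemma}

\subsection{Growth of the moments}

We put
\[
Y(\mu)=\frac{m_2}{m_1^2},\qquad\hat\mu=D_{1/m_1}\mu .
\]
Both $Y$ and $\beta$ are invariant under dilations.

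\begin{lemma}\label{L.beta}
Let $\kappa=8\sqrt2-11=0.3137\ldots$. For probability measures with $m_2<\infty$ we have
\begin{align}
\beta(\mu)&\ge\frac32+\frac\kappa2\Big(1-\sqrt{(Y(\mu)-1)/3}\Big),\label{betalower}\\
|\beta(\mu)-\beta(\nu)|&\le C\|\hat\mu-\hat\nu\|.\label{betalip}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $m_1(\mu)=m_1(\nu)=1$. The function $r^2Q(r,1)$ equals $\frac32r^2+O(r^3)$ near zero and has third derivative $6V$. By Taylor's formula and homogeneity,
\begin{equation}\label{QV}
Q(r,s)=\frac32s+3\int_0^\infty\Big(1-\frac zr\Big)_+^2V\Big(\frac zs\Big)dz
=\frac32s+3r\int_0^1(1-p)^2V\Big(\frac{pr}s\Big)dp .
\end{equation}
Since $Q$ is symmetric, the first expression gives
\[
\beta(\mu)-\beta(\nu)=\frac32\int_0^\infty(U_\mu-U_\nu)(z)\int V\Big(\frac zs\Big)(\mu+\nu)(ds)\,dz,
\]
and \eqref{betalip} follows.

For $r\le s$, the second expression in \eqref{QV} and Lemma \ref{L.FV}(c) give $Q(r,s)\ge\frac32s+r(Q(1,1)-\frac32)$. As $Q(1,1)=3+\kappa$, we obtain
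\[
Q(r,s)\ge\tfrac32(r+s)+\kappa\min(r,s).
\]
It remains to use the classical bound for Gini's mean difference \cite{Gla}. If $R(p)$ is the quantile function of $\mu$, then by the Cauchy--Schwarz inequality
\[
\iint\min(r,s)\,d\mu\,d\mu=1-\int_0^1(2p-1)(R(p)-1)\,dp\ge1-\sqrt{(Y-1)/3}.\qedhere
\]
\end{proof}

\begin{lemma}\label{L.Y}
Atomic solutions satisfy $Y(\mu_t)\le\max\big(\frac74,\,Y(\mu_0)-\frac t{50}\big)$. Furthermore, $Y(\mu)\le\frac74$ implies $\beta(\mu)>1.578$.
\end{lemma}

\begin{proof}
The second claim follows from \eqref{betalower}, since $\kappa/4>0.078$. By \eqref{moments} we have $Y'=2-(2\beta-2)Y$. Put $\sigma=\sqrt{(Y-1)/3}$. On $[\frac74,4]$ the function $Y(1+\kappa(1-\sigma))$ has derivative
\[
1+\kappa(1-\sigma)-\frac{\kappa Y}{6\sigma}\ge1-\frac{4\kappa}3>0,
\]
and its value at $Y=\frac74$ exceeds $2.02$. Hence $Y'\le-\frac1{50}$ when $Y\in[\frac74,4]$. For $Y\ge4$ the same bound follows from $\beta\ge\frac32$.
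\end{proof}

\subsection{Small and large particles}

From now on $\nu_t$ denotes the solution with $\nu_0=\delta_1$. By Lemma \ref{L.Y} it satisfies $Y\le\frac74$ and $\beta>1.578$ at all times.

\begin{lemma}\label{L.tight}
We have $\hat\nu_t\big((0,\frac14e^{-2\tau}]\big)\le e^{-\tau/7}$ for $t\ge\tau\ge0$. Moreover $\sup_t\int e^{ar^2}d\hat\nu_t<\infty$ for some $a>0$.
\end{lemma}

\begin{proof}
The Paley--Zygmund inequality gives $\nu_t([m_1/2,\infty))\ge1/(4Y)\ge\frac17$. Let $\ell=\frac12m_1(\nu_{t-\tau})$, and let $g$ be smooth and nonincreasing, with $g=1$ on $(0,\ell/2]$ and $g=0$ on $[\ell,\infty)$. Keeping only $s\ge\ell$ in \eqref{weak}, we see that $\int g\,d\nu$ decays at least at rate $\frac17$ after time $t-\tau$. Since $\ell\ge\frac12e^{-2\tau}m_1(\nu_t)$ by \eqref{betabounds}, the first claim follows.

Let $M_k=m_{2k-2}$ be the $k$-th moment of $f$. From $K\le2(x+y)$ we get
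\[
M_k'\le2\sum_{j=1}^{k-1}\binom kjM_{j+1}M_{k-j},
\]
where the term $j=k-1$ is $2kM_k$. For $k\ge3$ we have $2\beta(k-1)-2k\ge k/10$. Therefore $N_k=M_k/\big((k-1)!\,m_1^{2k-2}\big)$ satisfies
\[
N_k'\le-\frac k{10}N_k+k\sum_{j=1}^{k-2}N_{j+1}N_{k-j},\qquad N_k(0)\le1 .
\]
The numbers $A_i=\sup_tN_{i+1}$ thus obey $A_1\le2$ and $A_i\le\max\big(1,10\sum_{j=1}^{i-1}A_jA_{i-j}\big)$. Comparison with the Catalan numbers gives $A_i\le80^i$, that is, $\int r^{2i}d\hat\nu_t\le80^i\,i!$.
\end{proof}

\section{Convergence proof}\label{S.convergence}

\subsection{The representation formula}

Fix atomic data $\sum_ip_i\delta_{r_i}$ with $m_1=1$. For $\theta\in[0,1]$ let $\mu^\theta_t$ be the atomic solution with the same weights $p_i$ and the radii
\begin{equation}\label{path}
r_i(\theta)=(1-\theta)r_i+\theta .
\end{equation}
Then $\mu_t^1=\nu_t$. A dot denotes the derivative with respect to $\theta$. In this subsection constants may depend on the data and on a bounded time interval. In particular $r_k^2$ is comparable to $|k|$, and $|\dot r_k|\le Cr_k$.

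\begin{lemma}\label{L.lip}
For $\theta,\theta'\in[0,1]$ we have $|c_k^{\theta'}-c_k^\theta|\le C|\theta'-\theta|\,|k|\,(c_k^\theta+c_k^{\theta'})$.
\end{lemma}

\begin{proof}
Put $\delta=|\theta'-\theta|$ and $\Delta(t)=\sum_l|l|\,|c_l^{\theta'}-c_l^\theta|$. There is a constant $C_0$ such that $|\lambda_k^{\theta'}-\lambda_k^\theta|\le C_0|k|(\delta+\Delta)$, and such that the logarithms of the $K_{kl}$ and of the nonzero initial values change by at most $C_0\delta$. Let
\[
\Lambda(t)=2C_0\delta+C_0\int_0^t(\delta+\Delta(\tau))\,d\tau .
\]
Duhamel's formula for \eqref{discrete} and induction on $|k|$ give $c_k^{\theta'}\le c_k^\theta\exp(|k|\Lambda-C_0\delta)$. The same holds with $\theta$ and $\theta'$ exchanged. Hence $|c_k^{\theta'}-c_k^\theta|\le|k|\Lambda\,(c_k^\theta+c_k^{\theta'})$. This implies $\Delta\le C\Lambda$, and Gronwall's lemma gives $\Lambda\le C\delta$.
\end{proof}

Fix $\theta$ and a sequence $\theta'\to\theta$. By Lemma \ref{L.lip}, \eqref{discrete} and the Arzel\`a--Ascoli theorem, along a subsequence the difference quotients of all $c_k$ converge locally uniformly in time. The limits $\gamma_k$ satisfy $|\gamma_k|\le C|k|c_k$. Since all moments are bounded, the difference quotients of $U_{\mu_t}(z)=\sum_kc_k(r_k-z)_+^2$ converge, pointwise and in $L^1(dz)$, to
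\begin{equation}\label{h}
h(t,z)=\sum_k\Big(\gamma_k(r_k-z)_+^2+2c_k\dot r_k(r_k-z)_+\Big).
\end{equation}
We call any such limit a \emph{variation} of $\mu=\mu^\theta$. All our solutions have unit mass, so $h(t,0)=0$.

The dilations of $\mu$ form another curve of solutions, with $\gamma_k=-2c_k$ and $\dot r_k=r_k$. Three times the corresponding function \eqref{h} is
\begin{equation}\label{n}
n(t,z)=-3z\,\partial_zU_{\mu_t}(z)=6\int\frac zs\Big(1-\frac zs\Big)_+\mu_t(ds).
\end{equation}
For $t>0$ this function is positive. We will use that $n(z)/z$ is nonincreasing and that
\begin{equation}\label{nmoments}
\int_0^\infty n\,dz=m_1,\qquad\int_0^\infty z\,n\,dz=\frac{m_2}2 .
\end{equation}

For $0<\xi<\eta$ we define
\begin{equation}\label{P}
P(\xi,\eta)=\big(12\xi+6(1-\eta)-\eta F(\xi)\big)\one_{\{\eta<\br\xi\}} .
\end{equation}

\begin{lemma}\label{L.rep}
We have $\partial_th=\cL h$ and $\partial_tn=\cL n$, where, with $z_s=\sqrt{(z^2-s^2)_+}$,
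\begin{equation}\label{L}
\begin{split}
\cL\varphi(z)=\int\mu_t(ds)\bigg[&-\Big(1+\frac zs\Big)^2\varphi(z)+\Big(1+\frac{z_s}s\Big)^2\frac{z_s^2}{z^2}\,\varphi(z_s)\\
&+\frac1s\int_0^zP\Big(\frac rs,\frac zs\Big)\varphi(r)\,dr-\frac z{s^2}\int_z^\infty F\Big(\frac rs\Big)\varphi(r)\,dr\bigg].
\end{split}
\end{equation}
If $\varphi$ is continuous and bounded on $(0,\infty)$ and decays faster than any power, then
\begin{equation}\label{column}
\int_0^\infty\cL\varphi\,dz=\int_0^\infty V_\mu\varphi\,dz,\qquad V_\mu(z)=\int V\Big(\frac zs\Big)\mu_t(ds).
\end{equation}
\end{lemma}

\begin{proof}
Write $T=\sqrt{r^2+s^2}$ and
\[
H_z(r,s)=(r+s)^2\big((T-z)_+^2-(r-z)_+^2-(s-z)_+^2\big).
\]
This function is symmetric and $C^1$, and $\partial_tU_{\mu_t}(z)=\frac12\sum_{k,l}c_kc_lH_z(r_k,r_l)$. Taking difference quotients in the time-integrated form of this identity, we get
\[
\partial_th(z)=\sum_lc_l\sum_k\big(\gamma_kH_z(r_k,r_l)+c_k\dot r_k\,\partial_rH_z(r_k,r_l)\big).
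\]
Both $H_z$ and $\partial_rH_z$ vanish at $r=0$, and $\partial_r^3H_z$ is a measure in $r$. Thus
\[
H_z(r,s)=\tfrac12r^2\,\partial_r^2H_z(0,s)+\tfrac12\int(r-y)_+^2\,\partial_r^3H_z(dy,s).
\]
The first term does not contribute, because $h(0)=0$. We obtain
\begin{equation}\label{LH}
\partial_th(z)=\int\frac{\mu_t(ds)}{2s^2}\int h(r)\,\partial_r^3H_z(dr,s).
\end{equation}
Now $(T-z)^2=(r-z)^2+s^2-2z(T-r)$. The density of $\partial_r^3H_z$ is therefore
\[
\begin{cases}
0&\text{for }r<z_s,\\
24r+12(s-z)-2zF(r/s)&\text{for }z_s<r<z,\\
-2zF(r/s)&\text{for }r>z .
\end{cases}
\]
In addition $\partial_r^2H_z$ jumps by $2(z_s+s)^2z_s^2/z^2$ at $r=z_s$ and by $-2(z+s)^2$ at $r=z$. This proves \eqref{L}, and the computation for $n$ is the same.

The radii $s$ are bounded below, so the integral over $z$ of the absolute value of the kernel in \eqref{L} grows at most polynomially in $r$. We may therefore integrate \eqref{LH} in $z$, with $\varphi$ in place of $h$. The function $\int_0^\infty H_z\,dz=\frac13(r+s)^2(T^3-r^3-s^3)$ has third derivative $2s^2V(r/s)$ with respect to $r$, and \eqref{column} follows.
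\end{proof}

\subsection{The contraction argument}

We measure a variation modulo dilations by
\begin{equation}\label{E}
E(t)=\int_0^\infty\frac{(h-\bar wn)^2}n\,dz=\int_0^\infty\frac{h^2}n\,dz-m_1\bar w^2,\qquad\bar w=\frac1{m_1}\int_0^\infty h\,dz,
\end{equation}
with the convention $0/0=0$ at $t=0$. The following estimate is the core of the paper. We prove it in Section \ref{S.main}.

\begin{prop}\label{P.main}
For every variation, $E$ is continuous on $[0,\infty)$ and locally absolutely continuous on $(0,\infty)$. For almost every $t$ we have $E'\le2.07\,E$, and
\[
E'\le1.57\,E\qquad\text{if }\;Y(\mu_t)\le\tfrac74 .
\]
\end{prop}

\begin{prop}\label{P.contraction}
If $\mu$ is a solution with $Y(\mu_0)\le Y_0$, then
\[
\|\hat\mu_t-\hat\nu_t\|\le Ce^{-t/250},
\]
where $C$ depends only on $Y_0$.
\end{prop}

\begin{proof}
By Lemma \ref{L.cont} and dilation invariance it suffices to treat atomic data with $m_1=1$. Along the curve \eqref{path} the data satisfy $m_1=1$ and $Y\le Y_0$.

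Let $\theta>0$ and let $h$ be a variation of $\mu^\theta$. In the next formulas the radii are evaluated at $\theta$. At time zero we have $n=\sum_ip_in_i$ and $h=\frac13\sum_ip_in_i\dot r_i/r_i$, where $n_i(z)=6(z/r_i)(1-z/r_i)_+$ has integral $r_i$. Since $r_i\ge\theta$, the Cauchy--Schwarz inequality gives
\[
E(0)\le\frac19\sum_ip_i\frac{\dot r_i^2}{r_i}\le\frac{Y_0}{9\theta}.
\]
By Proposition \ref{P.main} and \eqref{betabounds}, $E/m_1$ never grows at a rate larger than $0.57$. For $t\ge50Y_0$, Lemma \ref{L.Y} shows that it decays at least at rate $1.578-1.57=\frac1{125}$. Thus
\begin{equation}\label{Edecay}
\frac{E(t)}{m_1(t)}\le\frac{C(Y_0)}\theta\,e^{-t/125}.
\end{equation}

We have $U_{\hat\mu}(\zeta)=U_\mu(m_1\zeta)$ and $m_1=3\int U_\mu\,dz$. Along the sequence that defines $h$, the difference quotients of $U_{\hat\mu_t^\theta}$ therefore converge in $L^1(d\zeta)$ to $(h-\bar wn)(m_1\zeta)$. By \eqref{nmoments} the $L^1$ norm of this function is at most $(E/m_1)^{1/2}$. Every sequence $\theta'\to\theta$ has a subsequence that defines a variation, and so \eqref{Edecay} implies
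\[
\limsup_{\theta'\to\theta}\frac{\|\hat\mu_t^{\theta'}-\hat\mu_t^\theta\|}{|\theta'-\theta|}\le C(Y_0)\,\theta^{-1/2}e^{-t/250}.
\]
The curve $\theta\mapsto\hat\mu_t^\theta$ is Lipschitz on $[0,1]$ by Lemma \ref{L.lip}. Integration over $\theta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.main}]
Applying Proposition \ref{P.contraction} to $\mu_t=\nu_{t+\tau}$ gives $\|\hat\nu_{t+\tau}-\hat\nu_t\|\le Ce^{-t/250}$, uniformly in $\tau\ge0$. Together with Lemma \ref{L.tight} this shows that $\hat\nu_t$ converges weakly to a probability measure $\mu_*$ on $(0,\infty)$, with
\[
\|\hat\nu_t-\mu_*\|\le Ce^{-t/250},\qquad m_1(\mu_*)=1,\qquad Y(\mu_*)\le\tfrac74,\qquad\int e^{ar^2}d\mu_*<\infty .
\]
Put $b=2\beta(\mu_*)$. Then $3.15<b<3.32$ by Lemma \ref{L.Y} and \eqref{betabounds}.

Let $\mu_{*,\tau}$ be the solution that starts from $\mu_*$. The solution that starts from $\hat\nu_t$ is a dilation of $\nu_{t+\tau}$. By Lemma \ref{L.cont} we therefore have $\hat\mu_{*,\tau}=\lim_{t\to\infty}\hat\nu_{t+\tau}=\mu_*$. It follows that $m_1(\mu_{*,\tau})=e^{b\tau/2}$, so $\mu_*$ is a self-similar profile with rate $b$.

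Now let $\mu$ be any solution with $m_2(\mu_0)<\infty$. By Proposition \ref{P.contraction} we have $\|\hat\mu_t-\mu_*\|\le Ce^{-t/250}$. Then \eqref{betalip} gives $\beta(\mu_t)=\frac b2+O(e^{-t/250})$, and hence
\[
\lambda e^{-bt/2}m_1(\mu_t)=1+O(e^{-t/250})\qquad\text{for some }\lambda>0 .
\]
Since $\|D_\alpha\hat\mu-\hat\mu\|=|\alpha-1|/3$, this proves the estimate in (i). Any weak limit point of the rescaled measures on $[0,\infty]$ has the same function $U$ as $\mu_*$, and so equals $\mu_*$. This gives the weak convergence.

If $\mu$ is self-similar, then $\hat\mu_t$ does not depend on $t$. Hence it equals $\mu_*$, and the rate is $2\beta(\mu_*)=b$. This proves (ii). The behaviour of $\mu_*$ near zero is derived in Section \ref{S.zero}.
\end{proof}

\subsection{Proof of Proposition \ref{P.main}}\label{S.main}

\subsubsection{The energy identity}

Let $w=h/n$ and $r_{\min}=\min_ir_i$. For $z\le r_{\min}/2$ we have $n\ge cz$, and $|h|\le Cz$ because $h(0)=0$. For $z\ge r_{\min}/2$ we use $|h|\le C\sum_kc_k(r_k-z)_+r_k^3$ and the Cauchy--Schwarz inequality to find
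\[
\frac{h^2}n\le C\sum_{r_k>z}c_kr_k^7 .
\]
So $nw^2$ is bounded and decays faster than any power, locally uniformly in $t\ge0$. The last bound also shows that $nw^2\to0$ as $t\to0$ wherever $n(0,z)=0$. By dominated convergence, $E$ is continuous on $[0,\infty)$.

For $t>0$, Lemma \ref{L.rep} gives
\begin{equation}\label{pointwise}
\partial_t\frac{h^2}n=2w\,\cL h-w^2\cL n=\cL(nw^2)-\Gamma,\qquad\Gamma(z)=\cL\big[n\,(w-w(z))^2\big](z).
\end{equation}
The first term in \eqref{L} does not contribute to $\Gamma$. The second and third contribute nonnegative amounts, since $P\ge0$ by Lemma \ref{L.P} below. In the fourth term only $r\le\frac{12}5s$ gives a negative contribution. This contribution is integrable in $z$, locally uniformly in time, because $n(r)\le\frac rzn(z)$ for $r>z$.

We can therefore integrate \eqref{pointwise} in $z$ and $t$. We use \eqref{column} for $nw^2$, $h$ and $n$, and we put $v=w-\bar w$. Then $\int nv\,dz=0$, $E=\int nv^2\,dz$, and
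\begin{equation}\label{energy}
E'=\int_0^\infty V_\mu\,nv^2\,dz-\int_0^\infty\Gamma\,dz\le\int_0^\infty V_\mu\,nv^2\,dz-\iint_{y<z}J(y,z)\big(v(y)-v(z)\big)^2dy\,dz,
\end{equation}
where
\begin{equation}\label{J}
J(y,z)=\int\mu_t(ds)\Big[\frac{n(y)}s\,P\Big(\frac ys,\frac zs\Big)-\frac{y\,n(z)}{s^2}\,F\Big(\frac zs\Big)\Big].
\end{equation}

\subsubsection{A lower bound for the dissipation}

The first term in \eqref{J} absorbs almost all of the second one. To see this, put
\[
S(\xi,\eta)=P(\xi,\eta)-6(1-\eta)_+,\qquad B=\Big\{(\xi,\eta):\ \xi\ge\tfrac{\sqrt7}3,\ \br\xi\le\eta\le\tfrac{12}5\Big\}.
\]

\begin{lemma}\label{L.P}
For $0<\xi<\eta$ we have $S\ge0$ and
\begin{equation}\label{split}
\eta F(\eta)\le S(\xi,\eta)+2(1-\xi)_++\frac1{2\eta^3}\one_B(\xi,\eta).
\end{equation}
\end{lemma}

\begin{proof}
We use Lemma \ref{L.FV}(a),(b) throughout. If $\eta\ge\br\xi$, then $S=0$. Otherwise $S=12\xi-6(\eta-1)_+-\eta F(\xi)$, and there are two cases. If $\xi\le\frac12$, then $\eta\le1+\frac\xi4\le\frac98$, so $S\ge(12-\frac32-\frac{81}8)\xi\ge0$. If $\xi>\frac12$, then $\eta\le1+\xi\le3\xi$, so $S\ge(12-6-\frac{18}5)\xi>1$.

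Since $\eta F(\eta)\le1$, inequality \eqref{split} now holds if $\xi\le\frac12$ or if $\eta<\br\xi$. It also holds on $B$ and for $\eta\ge\frac{12}5$. In the remaining case we have $\xi<\frac{\sqrt7}3$ and $\eta\ge\br\xi$, so that $\eta F(\eta)\le\frac12\br\xi^{-3}$. The function $(1-\xi)\br\xi^3$ has derivative $-(1-3\xi+4\xi^2)\br\xi<0$, and its value at $\frac{\sqrt7}3$ is $(1-\frac{\sqrt7}3)\frac{64}{27}>\frac14$. Hence $\frac12\br\xi^{-3}\le2(1-\xi)$.
\end{proof}

With $\xi=y/s$ and $\eta=z/s$, the second term in the bracket in \eqref{J} is $\frac{n(z)}z\,\xi\,\eta F(\eta)$. We insert \eqref{split} and use
\[
\frac{n(z)}z\,\xi S\le\frac{n(y)}sS,\qquad\int2\xi(1-\xi)_+\,d\mu_t=\frac{n(y)}3,\qquad\int\frac6s(1-\eta)_+\,d\mu_t=\frac{n(z)}z .
\]
The result is
\begin{equation}\label{Jlower}
J(y,z)\ge\frac23\,\frac{n(y)n(z)}z-\int\frac{y\,n(z)}{s^2}\,\frac{\one_B(\xi,\eta)}{2\eta^4}\,\mu_t(ds).
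\end{equation}
For the last term we use $(v(y)-v(z))^2\le2v(y)^2+2v(z)^2$. In the part that contains $v(y)^2$ we also use $y\,n(z)\le z\,n(y)$. We are left with the integrals
\begin{align*}
\int\eta^{-3}\one_B\,d\eta&=\frac12\Big(\frac1{1+\xi^2}-\frac{25}{144}\Big)_+\one_{\{\xi\ge\sqrt7/3\}}=:\rho_1(\xi),\\
\eta^{-4}\int\xi\,\one_B\,d\xi&=\frac{\eta^2-\frac{16}9}{2\eta^4}\one_{[\frac43,\frac{12}5]}(\eta)\le\frac9{128}\one_{[\frac43,\frac{12}5]}(\eta)=:\rho_2(\eta).
\end{align*}
Thus, with $W=V+\rho_1+\rho_2$, inequality \eqref{energy} becomes
\begin{equation}\label{energy2}
E'\le\int_0^\infty nv^2\int W\Big(\frac zs\Big)\mu_t(ds)\,dz-\frac23\cD,\qquad
\cD=\iint_{y<z}\frac{n(y)n(z)}z\big(v(y)-v(z)\big)^2dy\,dz .
\end{equation}

\begin{lemma}\label{L.W}
For all $\xi>0$ we have $W(\xi)\le1.57+\dfrac2{4+9\xi}$.
\end{lemma}

\begin{proof}
We use Lemma \ref{L.FV}(d). For $\xi\le\frac34$ the claim follows from
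\[
(0.43-\tfrac\xi2)(4+9\xi)=1.72+1.87\xi-4.5\xi^2<2 .
\]
For $\frac34\le\xi<\frac{\sqrt7}3$ we have $W=V\le1.538$.

Where $\rho_1>0$ we have $\xi>0.88$ and
\[
\rho_1(\xi)-\frac2{4+9\xi}\le\frac1{4\xi}-\frac{25}{288}-\frac2{4+9\xi}=\frac{4+\xi}{4\xi(4+9\xi)}-\frac{25}{288}.
\]
The right-hand side is decreasing. It is less than $0.03$ at $\xi=0.88$ and less than $-0.02$ at $\xi=\frac43$. This suffices, since $1.538+0.03<1.57$ and $1.507-0.02+\frac9{128}<1.57$.

For the remaining values we have $\xi>2$ and $W\le1.507+\rho_2$. Here the claim holds because $\frac9{128}<\frac2{4+9\xi}$ for $\xi\le\frac{12}5$.
\end{proof}

Since $\cD\ge0$, the bound $E'\le2.07\,E$ follows from \eqref{energy2} and Lemma \ref{L.W}.

\subsubsection{A Poincar\'e inequality}

Now suppose that $Y(\mu_t)\le\frac74$. The right-hand side of \eqref{energy2} scales like $E$ under dilations, so we may assume that $m_1=1$ at the time under consideration. By \eqref{nmoments}, $n$ is then a probability density with mean at most $\frac78$. The function $s\mapsto2s/(4s+9z)$ is concave, so Lemma \ref{L.W} and Jensen's inequality give
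\begin{equation}\label{energy3}
E'\le1.57\,E+\int_0^\infty\frac{2\,nv^2}{4+9z}\,dz-\frac23\cD .
\end{equation}
Let $\omega(z,y)=\frac2{3y}$ for $y>z$ and $\omega(z,y)=\frac1{3z}$ for $y<z$. Then
\[
\omega(z,y)+\omega(y,z)=\frac1{\max(y,z)},\qquad\int_0^\infty\frac{n(y)}{\omega(z,y)}\,dy\le\frac32\cdot\frac78+3z\le\frac{4+9z}3 .
\]
As $\int nv\,dy=0$, we have $v(z)=\int n(y)(v(z)-v(y))\,dy$. By the Cauchy--Schwarz inequality,
\[
\frac{3\,v(z)^2}{4+9z}\le\int_0^\infty n(y)\,\omega(z,y)\big(v(z)-v(y)\big)^2dy .
\]
We multiply by $n(z)$, integrate and symmetrize. This gives $\int\frac{3nv^2}{4+9z}\,dz\le\cD$. Together with \eqref{energy3} it yields $E'\le1.57\,E$, and Proposition \ref{P.main} is proved.\qed

\subsection{The profile near zero}\label{S.zero}

We now prove the asymptotics in Theorem \ref{T.main}(iii). For $q>0$ let $g_q(r)=(1-e^{-qr^2})/(qr^2)$ and
\[
\Phi(q)=\int g_q\,d\mu_*,\qquad\chi(q)=\sqrt q\int r\,g_q\,d\mu_*,\qquad L(q)=\int e^{-qr^2}d\mu_* .
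\]
Then $L=(q\Phi)'$ and $0<L\le\Phi<1$. We insert $g_q$ into \eqref{weak} for the self-similar solution. After symmetrization the right-hand side is $-\frac q2\iint(r+s)^2g_q(r)g_q(s)\,d\mu_*\,d\mu_*$, and we find
\begin{equation}\label{Phi}
b\,q\,\Phi'=-\Phi+\Phi L-\chi^2 .
\end{equation}
In particular $bq\Phi'\le-\Phi(1-\Phi)$. Hence $\Phi\le Cq^{-1/b}$ and $\mu_*(\{r^2\le x\})\le Cx^{1/b}$. Since $\chi\le\int\min\big(r\sqrt q,(r\sqrt q)^{-1}\big)d\mu_*$ and $\frac1b<\frac12$, we also have $\chi\le Cq^{-1/b}$. Now \eqref{Phi} gives
\begin{equation}\label{Phi2}
b\,(q^{1/b}\Phi)'=q^{1/b-1}(\Phi L-\chi^2)=O(q^{-1-1/b}),
\end{equation}
so $q^{1/b}\Phi$ has a limit $c_0\ge0$ as $q\to\infty$.

Suppose that $c_0=0$. Then $\Phi=O(q^{-2/b})$ by \eqref{Phi2}. Since $b<4$, this implies $\Phi L=o(1/q)$ and $m_{-1}<\infty$, and thus $q\chi^2\to m_{-1}^2$. Integrating \eqref{Phi2} from $q$ to infinity, we obtain
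\[
m_{-2}=\lim_{q\to\infty}q\,\Phi(q)=\frac{m_{-1}^2}{b-1}.
\]
This contradicts $m_{-1}^2\le m_{-2}$, because $b>2$.

So $c_0>0$, and \eqref{Phi} gives $L=\Phi+q\Phi'\sim(1-\frac1b)c_0\,q^{-1/b}$. The function $L$ is the Laplace transform of the distribution of $r^2$ under $\mu_*$. Karamata's Tauberian theorem \cite[Section XIII.5]{Fel} now yields $\mu_*(\{r^2\le x\})\sim c\,x^{1/b}$ with $c>0$.\qed

\section{Appendix: Proof of Lemma \ref{L.FV}}

Expanding \eqref{FV} in powers of $1/r$ shows that $F\to0$, $V\to\frac32$ and $V',V''\to0$ as $r\to\infty$. In particular both functions are bounded.

\medskip
\emph{The function $F$.} The derivatives of $\br r$ of orders one to four are $r\br r^{-1}$, $\br r^{-3}$, $-3r\br r^{-5}$ and $(12r^2-3)\br r^{-7}$. By Leibniz' rule,
\[
F(r)=\frac{6(1+r)}{\br r^3}-\frac{3r(1+r)^2}{\br r^5}-6\Big(1-\frac r{\br r}\Big),\qquad F'(r)=\frac{3(3-r)(1-3r)}{\br r^7}.
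\]
So $F$ increases from $0$ on $[0,\frac13]$, decreases on $[\frac13,3]$, and increases to $0$ on $[3,\infty)$. On $[0,\frac13]$ we have $F'\le9(1-3r)$. Hence $F\le9r$ and $F\le\frac32$ everywhere. Furthermore $F(\frac12)=1.191\ldots$ and $F(\frac{12}5)=-516/13^5$. This proves (a).

The function $r^4F$ attains its maximum at a point of $(0,\frac{12}5)$, where $4F=-rF'$. At this point
\[
r^4F=\frac34(3-r)(3r-1)\frac{r^5}{\br r^7}\le\frac34\cdot\frac{16}3\cdot\frac27\Big(\frac57\Big)^{5/2}<\frac12 .
\]
Finally, $rF$ is at most $\frac32r$ for $r\le\frac12$, at most $\frac65r$ for $\frac12\le r\le\frac56$, and at most $\frac12r^{-3}$ for $r\ge\frac56$. Each of these bounds is at most one, and (b) follows.

\medskip
\emph{The function $V$.} The derivatives of $\br r^3$ of orders one to four are $3r\br r$, $6\br r-3\br r^{-1}$, $6r\br r^{-1}+3r\br r^{-3}$ and $9\br r^{-5}$. We find
\[
V(r)=\frac{6+15r+24r^2+35r^3+16r^4+20r^5}{2\br r^3}-1-8r-10r^2,\qquad V'''(r)=\frac{15\,(5r^2-14r+5)}{2\br r^9}.
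\]
In particular
\[
V(0)=2,\quad V'(0)=-\tfrac12,\quad V''(0)=-5,\quad V(\tfrac34)=1.538,\quad V(1)=\tfrac{29}{\sqrt2}-19=1.506\ldots
\]
The function $V'''$ is first positive, then negative, then positive again. Since $V''(0)<0$ and $V''(\infty)=0$, the set where $V''>0$ is a bounded interval $(a_1,a_2)$ with $a_1>0$. It is not empty, because $V'(0)<V'(\infty)=0$.

It follows that $V'$ has exactly one zero $r_0$, which lies in $(a_1,a_2)$. So $V$ decreases on $[0,r_0]$ and increases to $\frac32$ on $[r_0,\infty)$. As $V(1)>\frac32$, we have $r_0>1$. This gives (c) and the last two bounds in (d).

The function $V(r)-2+\frac r2$ is nonpositive on $[0,a_1]$ by concavity. It is convex on $[a_1,a_2]$ and negative at $\frac34<a_2$. Hence it is nonpositive on $[0,\frac34]$, which is the first bound in (d).\qed

\end{document}
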